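\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bk}{\breve k}
\newcommand{\bG}{\breve G}
\newcommand{\bL}{\breve L}
\newcommand{\bM}{\breve M}
\newcommand{\bQ}{\breve Q}
\newcommand{\bU}{\breve U}
\newcommand{\bV}{\breve V}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\oF}{\overline{\mathbb F}_q}
\newcommand{\CB}{\mathcal B}
\newcommand{\bB}{\breve{\mathcal B}}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
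\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ep}{\varepsilon}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Deligne--Lusztig spaces of twisted Levi subgroups]{The homology of $p$-adic Deligne--Lusztig spaces attached to twisted Levi subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Lusztig's infinite-dimensional Deligne--Lusztig space attached to an elliptic unramified twisted Levi subgroup $L$ of a reductive group $G$ over a local field of arbitrary residue characteristic. For a parabolic subgroup in good position, we prove that on all representations of $L$ with regular leading term, including wild and non-cuspidal ones, its Borel--Moore homology lies in one explicit degree and is an invertible bimodule. We also prove a transitivity theorem. For unramified Yu data it reduces the homology, degree by degree, to depth zero.
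\end{abstract}

\maketitle

\section{Introduction}

Fix a non-archimedean local field $k$ whose residue field $\Fq$ has characteristic $p$. Write $\bk$ for its completed maximal unramified extension and $F$ for the Frobenius. Let $G$ be a connected reductive $k$-group that is split over $\bk$. Let $L\subseteq G$ be a \emph{twisted Levi subgroup}, by which we mean a $k$-subgroup that is a Levi factor of a parabolic subgroup $P=LU$ defined over $\bk$. We assume that $L$ is \emph{elliptic}, that is, its center is anisotropic modulo the center of $G$. With $\overline U$ opposite to $U$, put $V=\overline U\cap FU$ and
\begin{equation}\label{eq:X}
X=X_{L,U}=\{g\in G(\bk): g\inv F(g)\in V(\bk)\}.
\end{equation}
This is a perfect ind-scheme over $\oF$ on which $G(k)$ acts from the left and $L(k)$ from the right. For a torus $L$ it is a form of the space introduced by Lusztig \cite{Lu}, who predicted that its homology converts regular characters into supercuspidal representations; see also \cite{Iv1}.

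The published computations for the whole space concern Coxeter tori \cite{Bo,Ch1,CI,INT}. In that case $X$ is a disjoint union of translates of its intersection with a parahoric subgroup \cite{Iv2,Ni}, so the problem is one about varieties of finite type. Ivanov and Nie \cite{IN1} determined the homology of the minimal Drinfeld stratum of this intersection. The parahoric varieties have since been treated for other elliptic tori \cite{IN2,LNY} and for twisted Levi subgroups \cite{Ch2,Ta}. In general, however, no such decomposition of $X$ is available. Moreover, $L(k)$ need not be compact modulo its center, and its action on $X$ then moves a parahoric variety through infinitely many others. In this article we compute the homology of $X$ itself, as a bimodule over the two $p$-adic groups.

Let $\Lambda$ be $\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$, with $\ell\ne p$. We denote by $H^i(X)$ the Borel--Moore homology of $X$, indexed by codimension (\S\ref{sec:homology}). It is built from the compactly supported cohomology of finite-dimensional models. For a smooth representation $\rho$ of $L(k)$ put
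\[
R^i_{L,G}(\rho)=H^i(X)\otimes_{L(k)}\rho .
\]

Fix $r>0$, a $\bk$-split maximal torus $T\subseteq L$, and the Weyl groups $W_L\subseteq W$. A Moy--Prasad type of $L$ of depth $r$ has a leading term, or \emph{class}, $\Omega\in (X^*(T)\otimes\oF)/W_L$; see \S\ref{sec:types}. Let $\Rep(L)_\Omega$ be the category of smooth representations all of whose irreducible subquotients contain a type of class $\Omega$. Write $\Omega_G$ for the image of $\Omega$ modulo $W$. We call $\Omega$ \emph{regular} if the stabilizer in $W$ of an element of $\Omega$ lies in $W_L$. Every type of $L$ is also a type of $G$. Let $\Rep(G)_{L,\Omega}$ be the category of smooth representations of $G(k)$ all of whose irreducible subquotients contain a type of $L$ of class $\Omega$. Finally, every $L$ is a Levi factor of a \emph{good} parabolic subgroup (Definition \ref{def:good}).

\begin{theorem}\label{thm:main}
Suppose that $P$ is good. Let $\Omega$ be the class of a type of $L(k)$ of depth $r>0$, and put $s=r\dim V$.
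\begin{itemize}
\item[(1)] Each $R^i_{L,G}$ maps $\Rep(L)_\Omega$ to $\Rep(G)_{\Omega_G}$.
\item[(2)] If $\Omega$ is regular, then $R^i_{L,G}$ vanishes on $\Rep(L)_\Omega$ for $i\neq s$.
\item[(3)] If $\Omega$ is regular, then
\[
R^s_{L,G}\colon \Rep(L)_\Omega\longrightarrow\Rep(G)_{L,\Omega}
\]
is an equivalence of categories. In particular it preserves irreducibility. An irreducible $\rho$ is cuspidal if and only if $R^s_{L,G}(\rho)$ is.
\end{itemize}
\end{theorem}

Part (1) is Proposition \ref{prop:leading}, and parts (2) and (3) are proved in \S\ref{sec:irred}. There is no condition on $p$ or $q$, and $\rho$ need not come from Yu's construction. For example, let $G=\mathrm{GL}_{mn}$ and $L(k)=\mathrm{GL}_m(k')$, with $k'/k$ unramified of degree $n$. The theorem applies to every irreducible $\rho$ of positive depth whose fundamental stratum has characteristic polynomial coprime to its transforms under the nontrivial elements of $\mathrm{Gal}(k'/k)$, also when $p$ divides $m$. When $L$ is a torus, the theorem confirms Lusztig's prediction for generic characters.

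For finite groups, Lusztig induction is transitive for a formal reason. That argument is not available here, because the Lang map of a loop group is not surjective. Nevertheless we have the following result, in which nothing is assumed about the position of $\rho$ relative to $M$.

\begin{theorem}\label{thm:trans}
Let $L\subseteq M\subseteq G$ be twisted Levi subgroups, and let $P$ be good and adapted to $M$. Let $\Omega$ be a class of $L$ of depth $r$ whose image modulo $W_M$ is regular for $M\subseteq G$. Put $s=r\dim V/(V\cap M)$. Then, functorially in $\rho\in\Rep(L)_\Omega$,
\[
R^{s+j}_{L,G}(\rho)\cong R^s_{M,G}\bigl(R^j_{L,M}(\rho)\bigr)\qquad\text{for all }j\in\mathbb Z .
\]
\end{theorem}

\begin{corollary}\label{cor:yu}
Let $L\subseteq G^0\subsetneq\dots\subsetneq G^d=G$ be twisted Levi subgroups, and let $P$ be good and adapted to all of them. Let $0<r_0<\dots<r_{d-1}$. For $i<d$, let $\phi_i$ be a character of $G^i(k)$, trivial on the derived group, which is $G^{i+1}$-generic of depth $r_i$ in the sense of \cite{Yu}. Put
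\[
\phi=\prod_i\phi_i|_{L(k)},\qquad s=\sum_i r_i\dim (V\cap G^{i+1})/(V\cap G^i).
\]
There is an exact, fully faithful functor $\mathcal I$ from representations of $G^0(k)$ of depth $<r_0$ to representations of $G(k)$, preserving irreducibility, such that
\[
R^{s+j}_{L,G}(\phi\otimes\rho)\cong\mathcal I\bigl(R^j_{L,G^0}(\rho)\bigr)
\]
for all $j$ and all $\rho$ of depth $<r_0$.
\end{corollary}

Both are proved in \S\ref{sec:depthzero}. For a torus $L$, the corollary applies to every character with a Howe factorization of this form, singular or not. For $L=G^0$, it says that one homology group of $X$ carries out the reduction to depth zero.

Equivalences of this shape have an algebraic history, from Howe--Moy \cite{HM} to Adler--Fintzen--Mishra--Ohara \cite{AFMO} and Dat--Fintzen \cite{DF}. The point here is that Lusztig's space, which does not depend on $r$ or $\Omega$, produces them, just as Lusztig's varieties produce the Bonnaf\'e--Rouquier equivalences \cite{BR} for finite groups. No Weil representation and no sign character has to be chosen.

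The proof tests $H^i(X)$ against Moy--Prasad types. We show that a type of regular class at a point $x$ sees only the $L(k)$-translates of $Y_x=X\cap G(\bk)_{x,0+}$ (Theorem \ref{thm:local}). For a Coxeter torus, $Y_x$ is the scheme studied in \cite{IN1}. The homologies of the $Y_x$ are then compared along geodesics in the building of $L$.

We do not compute the depth zero part of $H^i(X)$, and we do not treat arbitrary parabolic subgroups. In the Coxeter case the components of $X$ are pro-smooth, and on each of them our homology is dual, up to a shift, to the homology $f_\natural\Lambda$ used in \cite{IN1}. We make no claim about $f_\natural\Lambda$ in general.

\section{Notation and setup}

\subsection{General notation}
For an affine $\bk$-group $H$ we regard $\breve H=H(\bk)$ as a perfect ind-scheme over $\oF$ by means of the loop functor. Finite type and smoothness are meant up to perfection, and Tate twists are dropped. A \emph{level subgroup} of $\breve H$ is a closed connected pro-unipotent subgroup which is bounded and open for the valuation topology.

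We fix a nontrivial character $\psi\colon\Fq\to\Lambda^\times$, with Artin--Schreier sheaf $\CL_\psi$. We also fix $\Lambda$-valued Haar measures, and write $\CH(\cdot)$ for Hecke algebras, with $\CH(G)=\CH(G(k))$.

Let $\bB(L)\subseteq\bB(G)$ be the extended buildings over $\bk$, and let $\CB(L)\subseteq\CB(G)$ be their $F$-fixed points. We have $\bB(G)=\bU\cdot\bB(L)$. The Moy--Prasad subgroups are $\bG_{x,t}$ and, for $x\in\CB(G)$, $G_{x,t}=\bG_{x,t}^F$. For a subgroup $H$ put $\breve H_{x,t}=\breve H\cap\bG_{x,t}$. We refer to \cite{KP} for their standard properties.

Lie algebras are taken over $\bk$. Let $\Psi$ be the set of nonzero weights of the connected center $Z_L^\circ$ on $\fg$, so that $\fg=\fl\oplus\bigoplus_{a\in\Psi}\fg^a$ and $\fl^*\subseteq\fg^*$. The weights of $U$ and $\overline U$ form $\Psi^+$ and $\Psi^-$. Since $L$ is elliptic, a character of $L$ or of $Z_L^\circ$ which is trivial on $Z_G^\circ$ has $F$-average zero.

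\subsection{Types and their classes}\label{sec:types}
A \emph{type} of depth $t>0$ at $x\in\bB(G)$ is a coset $\sigma\in\fg^*_{x,-t}/\fg^*_{x,(-t)+}$. By the Moy--Prasad isomorphism it is also a homomorphism $\sigma\colon\bG_{x,t}\to\oF$. Two types \emph{meet} if the cosets intersect. In an apartment containing both points, this means that the homomorphisms agree on all affine root subgroups and all congruence subgroups of the torus on which both are defined.

A type fixed by $F$ is \emph{rational}. It gives the character $\psi\circ\sigma$ of $G_{x,t}$ and an idempotent $\ep_\sigma\in\CH(G)$. A representation $\pi$ \emph{contains} $\sigma$ if $\ep_\sigma\pi\ne0$. If $\ep_\sigma\gamma\ep_{\sigma'}\ne0$ for some $\gamma\in G(k)$, then $\sigma$ and $\gamma\sigma'$ have a rational element in common. We use the following theorem of Moy and Prasad (\cite{MP}, and \cite[II.5]{Vi} for $\overline{\mathbb F}_\ell$).
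\begin{itemize}
\item[(MP)] An irreducible representation of depth $t>0$ contains a type of depth $t$ which is semistable for the reductive quotient of the parahoric subgroup.
\end{itemize}
Such a type is disjoint from $\fg^*_{y,(-t)+}$ for all $y\in\bB(G)$, since otherwise the direction of $y$ would destabilize it.

Let $C$ be an algebraically closed valued extension of $\bk$ with value group $\mathbb R$ and residue field $\oF$, and fix $c\in C$ of valuation $r$. Each $\xi\in\fg^*\otimes C$ kills the nilradical of some Borel subalgebra. Indeed, $\xi$ gives a section of a vector bundle on the flag variety whose top Chern class has degree $\pm\#W$. Then $\xi$ induces an element $\nu\in X^*(T)\otimes C$, its \emph{eigenvalue}. By the Bruhat decomposition $\nu$ is unique up to $W$.

Now let $\xi\in\fg^*_{x,-r}$. Over $C$ the point $x$ is hyperspecial, $c\xi$ is integral, and every Borel subgroup extends to the reductive model. Hence $c\nu$ is integral, and its reduction $\bar\nu\in (X^*(T)\otimes\oF)/W$ depends only on the type of $\xi$. This is the \emph{class} of the type. Such invariants are studied in \cite{CDT,BhC}. Types of depth $r$ which meet have the same class. The relation of having the same class is preserved by $F$. From now on all classes are classes of rational types, so that the set of types of a given class is $F$-stable.

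\begin{lemma}\label{lem:serre}
A representation lies in $\Rep(G)_\Omega$ if and only if it is generated by its isotypic subspaces for types of class $\Omega$. In this case all types of depth $r$ which it contains have class $\Omega$.
\end{lemma}
\begin{proof}
Suppose that $\pi$ is so generated. Then every type contained in $\pi$ meets a type of class $\Omega$. This gives the last claim. With (MP) it also shows that the irreducible subquotients of $\pi$ have depth $\le r$, so they contain types of depth $r$. Conversely, for $\pi\in\Rep(G)_\Omega$, the quotient by the subrepresentation so generated has no irreducible subquotient.
\end{proof}

\subsection{Regular classes}
Types of $L$ will be called \emph{$L$-types}. We regard them also as types of $G$, through $\fl^*\subseteq\fg^*$. A rational $L$-type $\tau$ thus gives idempotents $e_\tau\in\CH(L)$ and $\ep_\tau\in\CH(G)$. The next lemma extends to regular classes the standard properties of generic elements \cite[\S8]{Yu}, \cite{KM}.

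\begin{lemma}\label{lem:regular}
Let $\Omega$ be regular, let $\tau$ be an $L$-type of class $\Omega$ at $x$, and let $\xi\in\tau\cap\fl^*$.
\begin{itemize}
\item[(1)] For $a\in\Psi$ and $t\in\mathbb R$, the form $\xi([\cdot,\cdot])$ induces a perfect pairing of $\fg^a_{x,t}/\fg^a_{x,t+}$ with $\fg^{-a}_{x,r-t}/\fg^{-a}_{x,(r-t)+}$.
\item[(2)] The map $u\mapsto u\xi$ is a bijection $\bU\to\xi+\fp^\perp$, and $u\xi\in\fg^*_{x,-r}$ if and only if $u\in\bU_{x,0}$.
\item[(3)] Each element of $\xi+\fg^*_{x,(-r)+}$ is $\bG_{x,0+}$-conjugate to an element of $\xi+\fl^*_{x,(-r)+}$.
\item[(4)] If $\tau'$ is an $L$-type of class $\Omega$ at $x'$, $g\in\bG$, and $g\tau'$ meets $\tau$, then $g\in\bG_{x,0+}\,\bL\,\bG_{x',0+}$.
\end{itemize}
For rational data, (3) and (4) hold with groups of $k$-points.
\end{lemma}
\begin{proof}
The determinant of $c\xi([\cdot,\cdot])$ on $\fg^a\times\fg^{-a}$ is invariant under conjugation of $\xi$ by $L(C)$. If $\xi$ kills the nilradical of a Borel subalgebra of $\fl$, the matrix is triangular with diagonal entries $\langle c\nu,\alpha^\vee\rangle$. These are units, because the reflection $s_\alpha\notin W_L$ does not fix $\bar\nu$. The reduction of the form on the lattices attached to $x$ over $C$ is the direct sum of the pairings in (1), for $t\in\mathbb R/\mathbb Z$. This proves (1).

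Part (2) follows from (1) by induction on the height of $a\in\Psi^+$. Part (3) follows from (1) by successive approximation, over $\bk$ or over $k$.

For (4) we may assume by (3) that $g\xi'=\xi$ with $\xi'\in\tau'\cap\fl^*$, and we must show that $g\in L$. After conjugating by elements of $L(C)$, both $\xi$ and $\xi'$ kill the nilradical of a Borel subgroup $B$ with $T\subseteq B\subseteq P$. Let $\nu,\nu'$ be their restrictions to $\operatorname{Lie}T$. If $g\in BwB$, then $w\nu'=\nu$. As $\bar\nu'\in W_L\bar\nu$, regularity gives $w\in W_L$. So $g\in P$. The same argument applies to the opposite parabolic subgroup.
\end{proof}

\begin{corollary}\label{cor:serre}
If $\Omega$ is regular, a representation of $G(k)$ generated by its isotypic subspaces for $L$-types of class $\Omega$ lies in $\Rep(G)_{L,\Omega}$.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:serre}, an irreducible subquotient contains a type $\sigma$ of depth $r$, at a point $y$. By Lemma \ref{lem:regular}(3) we may assume, after $G(k)$-conjugation, that $\sigma$ contains an element $\xi\in\fl^*$ of class $\Omega$. Write $y=ux$ with $u\in\bU$ and $x\in\bB(L)$. Then $u\inv\xi$ lies in $\fg^*_{x,-r}$, and so does its $\fl^*$-component $\xi$. By Lemma \ref{lem:regular}(2), $u$ fixes $x$. Thus $\sigma$ is an $L$-type.
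\end{proof}

\subsection{Good parabolic subgroups}
Let $\fa_L=X_*(Z_L^\circ\cap G_{\rm der})\otimes\mathbb C$. On this space $F$ has finite order and no nonzero fixed vector. The following notion is modelled on the good position of He and Nie \cite{HN}.

\begin{definition}\label{def:good}
We call $P$ \emph{good} if there are $\lambda_1,\dots,\lambda_m\in\fa_L$, with $F\lambda_j=e^{\mathrm i\theta_j}\lambda_j$ and $0<\theta_j\le\pi$, such that for every $a\in\Psi^+$ the sequence $a(\lambda_1),\dots,a(\lambda_m)$ has a first nonzero term $a(\lambda_{j(a)})$, and this term has positive real part. We call $P$ \emph{adapted} to a twisted Levi subgroup $M\supseteq L$ if an initial segment of the $\lambda_j$ lies in $\fa_M$ and defines in this way a parabolic subgroup $Q=MU_Q$.
\end{definition}

In the adapted case $P\subseteq Q$, and $P\cap M$ is good for $L\subseteq M$. Good parabolic subgroups adapted to a given chain of twisted Levi subgroups exist. Choose an eigenbasis of $\fa_L$ compatible with the flag of the subspaces $\fa_M$, replace vectors by their complex conjugates where necessary, and multiply them by generic scalars. \emph{From now on $P$ is good.}

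\subsection{Homology}\label{sec:homology}
Fix $x_0\in\CB(L)$. For a level subgroup $V'\subseteq\bV$ put
\[
d(V')=\dim(\bV_{x_0,0}:V')+\dim(\bV_{x_0,0+}:V'),
\]
where the terms are relative dimensions. The character $\chi_V=\det\mathrm{Ad}|_{\operatorname{Lie}V}$ of $L$ has $F$-average zero. So it takes unit values on $L(k)$, and $d$ is invariant under conjugation by $L(k)$.

Let $B\subseteq\bG$ be bounded, closed, and stable under left translation by an $F$-stable level subgroup $N$. Put $Z=X\cap B$. If $gV'g\inv\subseteq N$ for all $g\in B$, then
\[
Z_{N,V'}=\{(Ng,V'v)\in N\backslash B\times V'\backslash\bV: gvF(g)\inv\in N\}
\]
is a scheme of finite type. By Lang's theorem, $g\mapsto(Ng,V'g\inv F(g))$ makes $N^F\backslash Z$ a $V'$-torsor over $Z_{N,V'}$.

A \emph{piece} of $X$ is the preimage of a locally closed subset of such a model. For example, every bounded locally closed set of the form $X\cap S$ with $NS=S$ is a piece. Any piece $Z$ has models $Z_{N,V'}$ for small $N$ and $V'$. Shrinking $V'$ replaces a model by an affine space bundle over it, and shrinking $N$ replaces it by a finite \'etale cover. We define
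\[
H^i(Z)=\varinjlim_N H_c^{d(V')-i}(Z_{N,V'},\Lambda)^\vee,\qquad H^i(X)=\varinjlim_{Z\text{ closed piece}}H^i(Z).
\]
The transition maps are pullback along the covers and pushforward along closed immersions. The term indexed by $N$ is $H^i(Z)^{N^F}$. The space $H^i(X)$ is a smooth left $G(k)$-module and a smooth right $L(k)$-module. A closed piece of a piece gives the usual long exact sequence. If $L=G$, then $X=G(k)$ and $H^0(X)=\CH(G)$.

\section{Steinberg's cross-section}

For Borel subgroups, the first statement below is a form of the cross-section theorems of \cite{HL,NTY}. The proof follows the convexity method of \cite{NTY}.

\begin{proposition}\label{prop:St}
The map $(u,v)\mapsto u\inv vF(u)$ is an isomorphism of ind-schemes $\bU\times\bV\to\bU F(\bU)=\bU\bV$. Let $K\subseteq\bG$ be an $F$-stable subgroup with $K\cap\bU\bV=(K\cap\bU)(K\cap\bV)$. If $u\inv vF(u)\in K$, then $u,v\in K$.
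\end{proposition}

In particular $X$ is isomorphic to Lusztig's quotient $\{g:g\inv F(g)\in F\bU\}/(\bU\cap F\bU)$.

\begin{proof}
For $n\ge0$ let $\Psi_n$ be the set of $a\in F\Psi^+$ which lie in $\Psi^-$ or in $F\Psi^+\cap\dots\cap F^{n+1}\Psi^+$. For $a\in F\Psi^+$ let $j$ be the first index with $a(\lambda_j)\ne0$, and let $\varphi(a)\in(-\frac\pi2,\frac\pi2)$ be the argument of $e^{\mathrm i\theta_j}a(\lambda_j)$. Then $a\in F^{m+1}\Psi^+$ if and only if $\cos(\varphi(a)+m\theta_j)>0$. Hence
\[
a\in\Psi_n\iff\varphi(a)<\max\bigl(\theta_j-\tfrac\pi2,\ \tfrac\pi2-n\theta_j\bigr).
\]
Consider a positive combination of $a,b\in\Psi_n$. If their indices differ, it has the index and the argument of the one with smaller index. If the indices agree, its argument lies between $\varphi(a)$ and $\varphi(b)$. So $\Psi_n$ is the set of weights of a subgroup $H_n$. We have $H_0=FU$, $H_n=V$ for large $n$, and
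\[
H_n=(H_n\cap U)V,\qquad F(H_{n}\cap U)\subseteq H_{n+1}.
\]

For $z=wv$ with $w\in\bU$ and $v\in\bV$, put $z'=w\inv zF(w)=vF(w)$. Then $z'\in H_0$, and $z\in H_n$ implies $z'\in H_{n+1}$. A fixed number of these steps therefore $F$-conjugates $z$ into $\bV$. For uniqueness, suppose that $u\inv vF(u)=v'\in\bV$. From $u=vF(u)v'^{-1}$ we get $u\in H_n$ for all $n$ by induction, so $u=1$. The argument works on points with values in any perfect algebra. If $z\in K$, then all the steps take place in $K$.
\end{proof}

Let $N\subseteq\bG$ and $N'\subseteq\bL$ be $F$-stable level subgroups. We call a piece $Z$ \emph{saturated} for $(N,N')$ if $Z=X\cap NZN'\bU$. The next result says that such pieces exhaust $X$, although $\bU$ is unbounded.

\begin{proposition}\label{prop:bounded}
Every bounded subset of $X$ lies in a closed saturated piece.
\end{proposition}
\begin{proof}
Put $\Delta=2-F-F\inv$. For small $\epsilon>0$, both $\mu=\sum_j\epsilon^j\re\lambda_j$ and $\Delta\mu=\sum_j\epsilon^j(2-2\cos\theta_j)\re\lambda_j$ are positive on $\Psi^+$. Using an invariant scalar product and rational approximation, we find $\lambda\in X^*(L)$ such that $\lambda$ and $\Delta\lambda$ are positive on all coroots of $U$.

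If $\chi\in X^*(L)$ is dominant, then $f_\chi(\bar ulu)=\chi(l)$ extends to a regular function on $G$. Moreover $\overline ULU=\{f_\lambda\neq0\}$. So there is a finite-dimensional $G\times L$-stable space $D$ of right $U$-invariant functions on $G$ with two properties. It contains $f_\chi$ for $\chi$ in a set of generators of the monoid of dominant characters. And $D|_L$, together with $\lambda\inv$, generates $\bk[L]$.

Let $D_0\subseteq D$ be an $N\times N'$-stable lattice, and let $S\subseteq\bG$ be the set on which all $f\in D_0$ take integral values. It is closed and $S=NSN'\bU$. After scaling $D_0$, it contains the given bounded set. It remains to prove that $X\cap S$ is bounded.

By the Iwasawa decomposition, write $g\in X\cap S$ as $g=blu$, with $b$ in a fixed bounded set, $l\in\bL$ and $u\in\bU$. As $D$ is $G$-stable, $f(l)$ is bounded for each $f\in D$. Put $v=g\inv F(g)$ and $m=lF(l)\inv$. Then the bounded element
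\[
z=b\inv F(b)=luvF(u)\inv F(l)\inv
\]
lies in $Um\,FU$. Hence $z\inv\in\overline Um\inv U$ and $z\in F\overline U\,m\,FU$. It follows that $\lambda(m)\inv$ and $(F\lambda)(m)$ are bounded. Their product has the same absolute value as $(\Delta\lambda)(l)\inv$. Since $n\Delta\lambda-\lambda$ is dominant for large $n$, we deduce that $\lambda(l)\inv$ is bounded. Thus $l$ is bounded. Finally $uvF(u)\inv=(bl)\inv F(bl)$ is bounded, so $u$ is bounded by Proposition \ref{prop:St}.
\end{proof}

\section{Some properties of $X_{L,U}$}

\subsection{A vanishing criterion}
Let $N\subseteq\bG$ and $N'\subseteq\bL$ be $F$-stable level subgroups. Let $\sigma\colon N\to\mathbb G_a$ and $\tau\colon N'\to\mathbb G_a$ be $F$-equivariant homomorphisms of group schemes. They define idempotents $\ep_\sigma\in\CH(G)$ and $e_\tau\in\CH(L)$. Extend $\tau$ to $N'\bU$, trivially on $\bU$.

We call $g\in\bG$ \emph{relevant} if the pullback of $\CL_\psi$ under
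\[
g\inv Ng\cap N'\bU\longrightarrow\mathbb G_a,\qquad b\longmapsto\sigma(gbg\inv)-\tau(b)
\]
is trivial on the identity component. This depends only on $NgN'\bU$. The next proposition adapts the use of connected group actions in \cite[\S6]{DL}.

\begin{proposition}\label{prop:vanish}
If $Z$ is a saturated piece with no relevant element, then $\ep_\sigma H^i(Z)e_\tau=0$ for all $i$.
\end{proposition}
\begin{proof}
By Nakayama's lemma we may replace $\Lambda$ by a finite field of characteristic $\ell$. Put $B=NZN'$. Choose a level subgroup $U_1\subseteq\bU$ which is normalized by $N'$ and contains $\bU\cap B\inv B$. Let
\[
\Sigma=N\times^{N^F}Z\times^{N'^F}N'\times U_1 .
\]
Send $(a,g,n,u)$ to $h=agnu$ and $z=(nu)\inv g\inv F(g)F(nu)$. We claim that this identifies $\Sigma$ with the locally closed subscheme
\[
\{(h,z)\in BU_1\times\bU N'\bV: hzF(h)\inv\in N\}.
\]
Indeed, $hzF(h)\inv=aF(a)\inv$, and the $N'$-component of $z$ is $z_L=n\inv F(n)$. So Lang's theorem recovers $a$ and $n$ up to rational elements. Proposition \ref{prop:St} then recovers $u\in\bU$ and $g\in X$. We have $g\in Z$ because $Z$ is saturated, and $u\in U_1$ by the choice of $U_1$.

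Let $\CL$ be the pullback of $\CL_\psi$ under $\sigma(hzF(h)\inv)-\tau(z_L)$. The group $\Gamma_h=h\inv Nh\cap N'\bU$ acts on the fiber of $\Sigma$ over $h$ by left translation on $z$. As $h$ is not relevant, the restriction of $\CL$ to each orbit of $\Gamma_h^\circ$ is a nontrivial multiplicative local system.

The scheme $\Sigma$ is in two ways an inverse limit of schemes of finite type along composites of affine space bundles.
\begin{itemize}
\item[(a)] Use the models of $Z$ and finite-dimensional quotients of $N$, $N'$ and $U_1$.
\item[(b)] Divide $h$ on the left by small level subgroups of $N$. Divide $z$ on the left and on the right by small level subgroups of $N'\bU$ and of $\bV$. We take those of $N'\bU$ to be normal in a fixed large level subgroup.
\end{itemize}
Let $\CK$ be the pullback to $\Sigma$ of the dualizing complex of a term of (a). With the appropriate sign convention for $\CL_\psi$, the space $\ep_\sigma H^*(Z)e_\tau$ is a shift of $H^*(\Sigma,\CK\otimes\CL)$. Both $\CK$ and $\CL$ descend to a term $\Sigma'$ of (b), and the cohomology may be computed there.

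Every constructible complex on $\Sigma$ descends to both towers, and biduality can be checked after a smooth surjective pullback. So $\CK$ is a dualizing complex on $\Sigma'$. Let $i\colon O\to\Sigma'$ be the image of an orbit of some $\Gamma_h^\circ$. It is a torsor under a connected unipotent group, and $i^!\CK$ is dualizing on it. Two dualizing complexes on a connected scheme differ by a shift and a rank one local system \cite[I, 2.1]{SGA5}. Thus $i^!\CK$ is a shifted rank one local system.

This local system is constant. Indeed, the preimage of $O$ in $\Sigma$ comes from a locally closed subscheme of a term of (a), and the dualizing complex of that subscheme is constant on a dense open subset. So $i^!\CK$ becomes constant on a dense open subset of an affine space bundle over the smooth variety $O$.

We conclude that $H^*(O,i^!(\CK\otimes\CL))=0$. Now use that a constructible complex with vanishing costalks is zero, and that $*$-pushforward commutes with $!$-restriction. Apply this first to the quotient of the fiber of $\Sigma'$ over $h$ by $\Gamma_h^\circ$, and then to the projection of $\Sigma'$ to the $h$-coordinate. We get $H^*(\Sigma',\CK\otimes\CL)=0$.
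\end{proof}

\subsection{Leading terms}
Let $\tau$ be a rational $L$-type of depth $r$, and let $\sigma$ be a rational type of $G$ of depth $t\ge r$. We apply the above to the Moy--Prasad subgroups on which they are defined.

\begin{lemma}\label{lem:relevant}
If $g$ is relevant, there is $u\in\bU$ such that $(gu)\inv\sigma$ is a type at a point of $\bB(L)$ and contains an element $\xi+\eta$ with $\xi\in\tau\cap\fl^*$ and $\eta\in\fp^\perp$.
\end{lemma}
\begin{proof}
Choose $u$ such that the point $x$ of $(gu)\inv\sigma$ lies in $\bB(L)$. The element $gu$ is relevant, and a nonzero linear form on a vector group pulls $\CL_\psi$ back to a nontrivial sheaf. So $(gu)\inv\sigma$ vanishes on $\bU_{x,t}$, and its restriction to $L$ meets $\tau$.
\end{proof}

\begin{proposition}\label{prop:leading}
If $\tau$ has class $\Omega$, then $H^i(X)e_\tau\in\Rep(G)_{\Omega_G}$. Hence Theorem \ref{thm:main}(1) holds.
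\end{proposition}
\begin{proof}
Suppose that $H^i(X)e_\tau$ contains $\sigma$. By Propositions \ref{prop:bounded} and \ref{prop:vanish}, some $g\in X$ is relevant. Let $\xi+\eta$ be as in Lemma \ref{lem:relevant}. It lies in $\fg^*_{y,-r}$, where $y$ is obtained by translating the point of $\tau$ far enough in a suitable direction central in $L$. So $\sigma$ is not semistable if $t>r$. By (MP), all irreducible subquotients of $H^i(X)e_\tau$ have depth $\le r$. If $t=r$, then $\sigma$ has class $\Omega_G$, since $\xi+\eta$ and $\xi$ have the same eigenvalue.

For $\rho\in\Rep(L)_\Omega$, Lemma \ref{lem:serre} shows that $R^i_{L,G}(\rho)$ is a quotient of a direct sum of such modules.
\end{proof}

\subsection{Products}\label{sec:product}
For the rest of this section let $P$ be adapted to $M$, with $Q=MU_Q$. For Theorem \ref{thm:main} only the case $M=L$ is needed. We have $V=V_QV_M$ with $V_Q=\overline U_Q\cap FU_Q$ and $V_M=V\cap M$. Put $X_M=X_{M,U_Q}$ and $X^M=X\cap\bM$. Note that $X^L=L(k)$.

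Let $g\in X_M$ and $m\in X^M$ have Lang images $v_1$ and $v_2$. Then
\begin{equation}\label{eq:product}
(gm)\inv F(gm)=(m\inv v_1m)\,v_2,
\end{equation}
so $gm\in X$. Let $Z_1\subseteq X_M$ and $Z_2\subseteq X^M$ be closed pieces stable under $K=M_{y,t}$, where $y\in\CB(M)$ and $t>0$.

The Lang map $K\backslash Z_2\to\bV_M$ is finite. To see this, enlarge $Z_2$ and replace $K$ by $M_{y,0}$. The quotient is then quasi-finite over $\bV_M$, and closed in the product of $\bV_M$ with a projective subvariety of $\bM_{y,0}\backslash\bM$. By \eqref{eq:product}, $Z_1\times^KZ_2$ is closed in $X\times_{\bV_M}(K\backslash Z_2)$. Hence the multiplication map $Z_1\times^KZ_2\to X$ is finite.

The image of $m\in X^M$ in $(M/M_{\rm der})(\bk)$ is fixed by $F$. So $\chi_{V_Q}(m)$ is a unit, and conjugation by $m$ preserves the function $d$ on level subgroups of $\bV_Q$. By \eqref{eq:product}, the contracted product of sufficiently fine models of $Z_1$ and $Z_2$ is therefore an iterated affine space bundle, of the dimension prescribed by $d$, over a model of $Z_1\times^KZ_2$. The K\"unneth formula and finite pushforward, weighted by the volume of $K$, now give a $G(k)\times L(k)$-equivariant map
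\begin{equation}\label{eq:kunneth}
H^i(X_M)\otimes_{M(k)}H^j(X^M)\longrightarrow H^{i+j}(X).
\end{equation}

For $y\in\CB(M)$ put $Y_y=X_M\cap\bG_{y,0+}$. By \eqref{eq:product}, the map $Y_y\times^{M_{y,0+}}X^M\to X$ is injective. So its image $Y_yX^M$ is closed, and
\begin{equation}\label{eq:kunneth2}
H^*(Y_yX^M)=H^*(Y_y)\otimes_{M_{y,0+}}H^*(X^M).
\end{equation}

\begin{lemma}\label{lem:stratum}
We have $X\cap\bG_{y,0+}\bQ=Y_yX^M$.
\end{lemma}
\begin{proof}
Let $g=bmu\in X$ with $b\in\bG_{y,0+}$, $m\in\bM$ and $u\in\bU_Q$. Write $g\inv F(g)=v_Qv_M$. The $M$-component of $b\inv F(b)\in U_QM\overline U_Q$ is $mv_MF(m)\inv$, so this element lies in $\bM_{y,0+}$. By Lang's theorem we can change $b$ and $m$ to make it trivial. Then $m\in X^M$, and $gm\inv=bu'\in X_M$ with $u'\in\bU_Q$. Proposition \ref{prop:St} for $Q$ gives $u'\in\bG_{y,0+}$. Thus $gm\inv\in Y_y$. The other inclusion is clear.
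\end{proof}

\subsection{Localization}

\begin{theorem}\label{thm:local}
Let $\Omega$ be a regular class of $M$, and let $\tau$ be a rational $L$-type whose class as an $M$-type is $\Omega$.
\begin{itemize}
\item[(1)] The module $H^i(X)e_\tau$ lies in $\Rep(G)_{M,\Omega}$.
\item[(2)] If $\sigma$ is a rational $M$-type of class $\Omega$ at $y$, then the natural map $\ep_\sigma H^i(Y_yX^M)e_\tau\to\ep_\sigma H^i(X)e_\tau$ is an isomorphism.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\sigma$ be any rational type of $G$ of depth $r$, and let $g\in X$ be relevant. The $\fm^*$-component of the element $\xi+\eta$ of Lemma \ref{lem:relevant} has class $\Omega$. Applying Lemma \ref{lem:regular}(2) to $Q$, we can write
\[
g=g_1u,\qquad u\in\bU_Q,
\]
where $\sigma_1=g_1\inv\sigma$ is an $M$-type of class $\Omega$ at some point $x\in\bB(M)$.

In the situation of (2), Lemma \ref{lem:regular}(4) and $g_1x=y$ give $g_1\in\bG_{y,0+}\bM$. So all relevant elements of $X$ lie in $\bG_{y,0+}\bQ$. If $Z$ is a closed saturated piece, then by Lemma \ref{lem:stratum} the set $Z\smallsetminus Y_yX^M$ is a saturated piece with no relevant element. Now (2) follows from Propositions \ref{prop:vanish} and \ref{prop:bounded}.

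For (1) it suffices, by Proposition \ref{prop:leading} and its proof, to show that $\sigma$ is $G(k)$-conjugate to an $M$-type of class $\Omega$. Write $g\inv F(g)=v_Qv_M$. The element
\[
z=g_1\inv F(g_1)=uv_Qv_MF(u)\inv\in\bU_Q\,v_M\,\bV_Q
\]
carries $F\sigma_1$ to $\sigma_1$. By Lemma \ref{lem:regular}(4), $z\in\bG_{x,0+}\bM$. Comparing $M$-components gives $z\in\bG_{x,0+}v_M$. So $v_MF$ fixes $x$ and $\sigma_1$.

In particular the Newton point of $v_M$ is trivial. Its Kottwitz invariant is trivial because $v_M\in\bV_M$. Therefore $v_M=m\inv F(m)$ for some $m\in\bM$ \cite{Ko}. Then the type $m\sigma_1$ is rational, and the Lang image of $g_1m\inv$ lies in $\bG_{mx,0+}$. By Lang's theorem, $g_1m\inv\in\gamma\bG_{mx,0+}$ with $\gamma\in G(k)$. Thus $\sigma=\gamma m\sigma_1$.
\end{proof}

\section{The minimal Drinfeld stratum}

In this section and the next, $M=L\neq G$ and $\Omega$ is a regular class of $L$. Let $\tau$ be a rational $L$-type of class $\Omega$ at $x$. Recall that $Y_x=X\cap\bG_{x,0+}$ and $s=r\dim V$.

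The $G_{x,r+}$-invariants of $H^i(Y_x)$ are computed by the image of $Y_x$ in $\bG_{x,0+}/\bG_{x,r+}$. In this quotient $L_{x,r}$ is central. Hence
\begin{equation}\label{eq:central}
\text{the left and right actions of $L_{x,r}$ on $H^i(Y_x)^{G_{x,r+}}$ agree.}
\end{equation}

\begin{proposition}\label{prop:Y}
We have $\ep_\tau H^i(Y_x)=0$ for $i\ne s$. The space $\ep_\tau H^s(Y_x)$ is an invertible bimodule over $\ep_\tau\CH(G_{x,0+})$ and $e_\tau\CH(L_{x,0+})$.
\end{proposition}

For Coxeter tori this is the generic case of \cite[Theorem 1.1]{IN1}, with the degree shifted by $\dim\bV_{x,0}/\bV_{x,0+}$. When $\tau$ comes from a generic character, Takaya \cite{Ta} makes a similar reduction to a Heisenberg group.

\begin{proof}
\emph{Step 1.} Let $J$ be the group generated by $\bL_{x,r}$ and the depth $r/2$ subgroups of $U$ and $\overline U$ at $x$. Define $J_+$ in the same way with $(r/2)+$. Both are $F$-stable and normalized by $\bL_{x,0+}$. Put $K=J\bL_{x,0+}$. Extend $\tau$ to a homomorphism $\hat\tau\colon J_+\to\mathbb G_a$, trivial on the subgroups of $U$ and $\overline U$.

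By Proposition \ref{prop:St} we have $X\cap\bG_{x,0+}\bU=Y_x$ and $X\cap K\bU=X\cap K$. So $Y_x\smallsetminus K$ is saturated for $(J_+,\bL_{x,r})$. We claim that it has no element relevant for $(\hat\tau,\tau)$.

Relevance is unchanged by right multiplication by $\bL_{x,0+}\bU$. So it suffices to consider $\bar u\in\overline U(\bk)$ of exact depth $t$ at $x$, where $0<t<r/2$. For $w\in\bU_{x,r-t}$ we have $\bar uw\bar u\inv\in J_+$ and
\begin{equation}\label{eq:comm}
\hat\tau(\bar uw\bar u\inv)-\hat\tau(w)=\tau([\bar u,w]).
\end{equation}
By Lemma \ref{lem:regular}(1), this is a nonzero linear form in $w$ modulo $\bU_{x,(r-t)+}$. This proves the claim. Proposition \ref{prop:vanish} and \eqref{eq:central} give
\[
\ep_{\hat\tau}H^i(Y_x)=\ep_{\hat\tau}H^i(X\cap K).
\]

\emph{Step 2.} The group $\mathsf H=J/\ker\hat\tau$ is a central extension of
\[
\mathsf W=\bigoplus_{a\in\Psi}\fg^a_{x,r/2}/\fg^a_{x,(r/2)+}
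\]
by $\mathbb G_a$. Its commutator form $\omega$ is nondegenerate by Lemma \ref{lem:regular}(1). Put $\mathsf V=\bV_{x,r/2}/\bV_{x,(r/2)+}\subseteq\mathsf H$ and $n=\dim\mathsf V$. The model of $X\cap J$ for $(\ker\hat\tau,\bV_{x,(r/2)+})$ is the smooth affine variety
\[
\mathsf Y=\{h\in\mathsf H:h\inv F(h)\in\mathsf V\},
\]
of dimension $n$. We claim that the $\psi^{\pm1}$-parts of $H_c^*(\mathsf Y,\Lambda)$ are the Heisenberg representations of $\mathsf H^F$, placed in degree $n$.

Each part is a multiple of the Heisenberg representation, and lies in degrees $\ge n$ by affineness. So it suffices to show that their tensor product over $\mathsf H^F$ is a line in degree $2n$. We have
\[
\mathsf H^F\backslash(\mathsf Y\times\mathsf Y)=\{(v,v',h)\in\mathsf V\times\mathsf V\times\mathsf H:F(h)=v\inv hv'\}.
\]
Hence this tensor product is the compactly supported cohomology of
\[
\{(v,w)\in\mathsf V\times\mathsf W:F(w)-w\in\mathsf V\}
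\]
with coefficients in the pullback of $\CL_\psi$ under a function $\pm\omega(v,w)+f(w)$. Integrating over $v$ gives a shift by $2n$ and restricts $w$ to $\mathsf V^\perp$.

These conditions force $w=0$. Indeed, $w_{Fa}=F(w_a)$ unless $Fa$ is a weight of $V$. Each $F$-orbit in $\Psi$ contains both signs, so the weights of $V$ cut it into segments. Each segment contains a weight $a\in\Psi^+\cap F\Psi^-$. For this weight, $-a$ is a weight of $V$, so $w_a=0$. The claim follows.

\emph{Step 3.} We have $X\cap K=(X\cap J)L_{x,0+}$, and $\bL_{x,0+}$ acts trivially on $\mathsf H$ by conjugation. Let $\eta$ be the Heisenberg representation with central character $\psi$. Then
\[
\ep_{\hat\tau}H^*(Y_x)=\eta\otimes e_\tau\CH(L_{x,0+}),\qquad \ep_{\hat\tau}\CH(K^F)=\End(\eta)\otimes e_\tau\CH(L_{x,0+}).
\]

The idempotents $\gamma\ep_{\hat\tau}\gamma\inv$, for $\gamma\in G_{x,0+}/K^F$, are orthogonal. Indeed, modulo $L_{x,0+}$, an element $\gamma\notin K^F$ has some depth $t<r/2$ and leading term outside $\fl$. Then the computation \eqref{eq:comm}, with $w\in J_+^F\cap G_{x,r-t}$, shows that $\ep_{\hat\tau}\gamma\ep_{\hat\tau}=0$. Moreover $[G_{x,0+}:K^F]=[J_+^F:G_{x,r}]$ by Lemma \ref{lem:regular}(1). Comparing ranks, we see that these idempotents add up to $\ep_\tau$.

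So induction from $K^F$ is an equivalence from $\ep_{\hat\tau}\CH(K^F)$-modules to $\ep_\tau\CH(G_{x,0+})$-modules, with inverse given by multiplication by $\ep_{\hat\tau}$. This proves the proposition, with the degree $s'=d(\bV_{x,(r/2)+})-n$ in place of $s$.

\emph{Step 4.} Take an apartment of $\bB(L)$ containing $x$ and $x_0$, with a hyperspecial origin. With $\beta(t)=\lfloor t\rfloor+\lceil t\rceil$, counting affine roots gives
\[
s'=\sum_{\alpha\text{ root of }V}\bigl(\beta(\tfrac r2-\alpha(x))-\beta(-\alpha(x_0))\bigr).
\]
The function $\beta(t)-2t$ is odd and has period $1$.

The filtrations of $\fg^a$ and $\fg^{Fa}$ at $x$ have the same jumps. Each $F$-orbit in $\Psi$ meets $\Psi^-\cap F\Psi^+$ and $\Psi^+\cap F\Psi^-$ equally often. So the multiset of the $\alpha(x)\in\mathbb R/\mathbb Z$ is stable under negation, and the same holds for $x_0$. By Lemma \ref{lem:regular}(1), the multiset for $x$ is also stable under translation by $r$. Thus the periodic terms cancel, and $s'=r\dim V-2\chi_V(x-x_0)$. The last term vanishes, since $x$ and $x_0$ are fixed by $F$ and $\chi_V$ has $F$-average zero.
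\end{proof}

\section{Irreducibility}\label{sec:irred}

\subsection{Concentration in one degree}
For $x\in\CB(L)$ let $e_x=\sum e_\tau$ and $\ep_x=\sum\ep_\tau$, where $\tau$ runs over the rational $L$-types of class $\Omega$ at $x$. Put $\CE_x=\ep_xH^s(Y_x)$. By Proposition \ref{prop:Y}, this is an invertible bimodule over $\ep_x\CH(G_{x,0+})$ and $e_x\CH(L_{x,0+})$.

Let $\CE^i=\sum_xH^i(X)e_x$. It is a sub-bimodule of $H^i(X)$, and it lies in $\Rep(G)_{L,\Omega}$ by Theorem \ref{thm:local}(1). Every $\rho\in\Rep(L)_\Omega$ has a presentation by direct sums of the modules $\CH(L)e_x$, so $R^i_{L,G}(\rho)=\CE^i\otimes_{L(k)}\rho$. We claim that the natural map
\begin{equation}\label{eq:left}
\ep_xH^i(Y_x)\otimes_{L_{x,0+}}\CH(L)\longrightarrow\ep_x\CE^i
\end{equation}
is an isomorphism. By \eqref{eq:central}, both sides are generated as right modules by the images of the $e_{x'}$. So by Lemma \ref{lem:serre} it suffices to check the claim after right multiplication by each $e_{x'}$. This is Theorem \ref{thm:local}(2).

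An object of $\Rep(G)_{L,\Omega}$ killed by all $\ep_x$ is zero. Hence $\CE^i=0$ for $i\ne s$, which proves Theorem \ref{thm:main}(2).

Write $\CE=\CE^s$ and $R=R^s_{L,G}$. By \eqref{eq:left} we may regard $\CE_x$ as a subspace of $\CE$, and
\begin{equation}\label{eq:epsR}
\ep_xR(\rho)=\CE_x\otimes_{L_{x,0+}}e_x\rho .
\end{equation}
It remains to describe $\CE$ from the other side. Put $I_x=\CH(G)\otimes_{G_{x,0+}}\CE_x$. It lies in $\Rep(G)_{L,\Omega}$ by Corollary \ref{cor:serre}. Let $\Phi_x\colon I_x\to\CE e_x$ be the natural map.

\subsection{Nearby points}
For $x,y\in\CB(L)$ write $x\prec y$ if
\[
\bG_{x,t+}\subseteq\bG_{y,t+}\subseteq\bG_{y,t}\subseteq\bG_{x,t}\qquad\text{for } t=0 \text{ and } t=r.
\]
This holds for all $y$ near $x$. If $x\prec y$, then $Y_x\subseteq Y_y$ and $e_y=e_xe_y$, and the idempotents $\ep_x$ and $\ep_y$ commute. By \eqref{eq:central}, $\ep_y\CE_x=\CE_xe_y$.

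\begin{lemma}\label{lem:near}
If $x\prec y$, the inclusion $Y_x\subseteq Y_y$ induces isomorphisms
\[
\CE_xe_y\otimes_{L_{x,0+}}\CH(L_{y,0+})\cong\ep_x\CE_y,\qquad \Ind_{G_{x,0+}}^{G_{y,0+}}(\CE_xe_y)\cong\CE_y .
\]
Hence $I_y=I_xe_y$, compatibly with the maps $\Phi$ and the right action of $L_{x,0+}$.
\end{lemma}
\begin{proof}
By \eqref{eq:left}, both sides of the first map become $\ep_x\ep_y\CE$ after applying the faithfully exact functor $\otimes_{L_{y,0+}}\CH(L)$. So this map is an isomorphism. Put $D=G_{x,0+}L_{y,0+}$. As $L_{y,0+}$ normalizes $Y_x$, we get $\ep_x\CE_y=\Ind_{G_{x,0+}}^D(\CE_xe_y)$.

Now $\ep_y$ is the sum of the $\ep_\sigma$, where $\sigma$ runs over the types at $x$ that extend an $L$-type of class $\Omega$ at $y$. The $L$-types among them contribute $\ep_x\ep_y$. By Lemma \ref{lem:regular}(3), each $\sigma$ is $G_{y,0+}$-conjugate to one of these $L$-types. By Lemma \ref{lem:regular}(4), the conjugating element is unique modulo $D$. So $\ep_y$ is the orthogonal sum of the conjugates of $\ep_x\ep_y$ under $G_{y,0+}/D$. Thus $\CE_y=\Ind_D^{G_{y,0+}}(\ep_x\CE_y)$.
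\end{proof}

The next lemma is a consistency relation of the kind used by Meyer and Solleveld \cite{MS}.

\begin{lemma}\label{lem:convex}
Let $y$ lie on the geodesic $[z,x]\subseteq\CB(L)$. Then $\ep_z\ep_y\ep_x=\ep_z\ep_x$, and $e_ze_ye_x=e_ze_x$.
\end{lemma}
\begin{proof}
For $t=r$ and $t=r+$ we have $G_{y,t}=(G_{y,t}\cap G_{z,t})(G_{y,t}\cap G_{x,t})$. Taking $t=r+$ gives $\ep_z\ep_x=\sum_\sigma\ep_z\ep_\sigma\ep_x$, the sum being over all rational types of depth $r$ at $y$. If a term is nonzero, then $\sigma$ meets $L$-types of class $\Omega$ at $z$ and at $x$. An affine root with value $r$ at $y$ has value $\ge r$ at $z$ or at $x$. So $\sigma$ vanishes on the affine root subgroups outside $L$, and it is an $L$-type of class $\Omega$. The proof for $L$ is the same.
\end{proof}

\subsection{Invertibility}

\begin{proposition}\label{prop:right}
The map $\Phi_x\colon I_x\to\CE e_x$ is an isomorphism.
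\end{proposition}
\begin{proof}
It suffices to prove this after applying $\ep_z$, for each $z\in\CB(L)$.

Subdivide $[z,x]$ by points $z=z_0,z_1,\dots,z_n=x$ such that $z_i\prec z_{i+1}$ or $z_{i+1}\prec z_i$ for each $i$. Lemma \ref{lem:near} gives a map $I_{z_i}\to I_{z_{i+1}}$. It is multiplication by $e_{z_{i+1}}$ in the first case, and the inclusion in the second. Let $w_i\colon I_{z_i}\to I_x$ be the composite of these maps, and put $w_{z,x}=w_0$. The map $w_i$ commutes with $G(k)$ and with $L_{z_i,0+}\cap L_{x,0+}$. By Lemma \ref{lem:convex},
\begin{equation}\label{eq:walk}
\Phi_x(w_{z,x}(m))=me_x\qquad\text{for }m\in\CE_z .
\end{equation}

We claim that, inside $I_x$,
\begin{equation}\label{eq:span}
\ep_z\CE_x\subseteq w_{z,x}(\CE_z)\,\CH(L_{x,0+}).
\end{equation}
Put $T_i=w_i(\CE_{z_i})\CH(L_{x,0+})$, so that $T_n=\CE_x$. By Lemma \ref{lem:convex} we have $\ep_z\ep_x=\ep_{z_0}\cdots\ep_{z_n}$. So it suffices to show that $\ep_{z_i}T_{i+1}\subseteq T_i$.

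If $z_{i+1}\prec z_i$, this follows from $\ep_{z_i}\CE_{z_{i+1}}\subseteq\CE_{z_i}$. If $z_i\prec z_{i+1}$, then Lemma \ref{lem:near} gives
\[
\ep_{z_i}\CE_{z_{i+1}}=\CE_{z_i}e_{z_{i+1}}\CH(L_{z_{i+1},0+}).
\]
As $z_{i+1}\in[z_i,x]$, we have $L_{z_{i+1},0+}=L_{z_i,0+}(L_{z_{i+1},0+}\cap L_{x,0+})$. The first factor preserves $\CE_{z_i}e_{z_{i+1}}$, and $w_{i+1}$ commutes with the second. This proves \eqref{eq:span}.

Let $l$ run over representatives of $L_{z,0+}\backslash L(k)/L_{x,0+}$. By \eqref{eq:left},
\begin{equation}\label{eq:double}
\ep_z\CE e_x=\bigoplus_l\CE_z\otimes_{L_{z,0+}\cap L_{lx,0+}}e_{lx}\CH(L_{lx,0+})\,l .
\end{equation}
Since $Y_{lx}l=lY_x$, right translation by $l$ identifies $I_{lx}$ with $I_x$, compatibly with the maps $\Phi$. Define
\[
\Theta\colon\ep_z\CE e_x\to\ep_zI_x,\qquad m\otimes hl\mapsto w_{z,lx}(m)\,hl .
\]
By \eqref{eq:walk}, $\Phi_x\Theta$ is the identity.

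By Lemma \ref{lem:regular}(4), we have $\ep_z\gamma\CE_x=0$ unless $\gamma\in G_{z,0+}L(k)G_{x,0+}$. So $\ep_zI_x$ is spanned by the subspaces $\CH(G_{z,0+})\ep_z\CE_{lx}l$. By \eqref{eq:span}, each of them lies in the image under $\Theta$ of the corresponding summand of \eqref{eq:double}. Thus $\Theta$ is surjective, and it is inverse to $\ep_z\Phi_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
The right adjoint of $R$ is $R'(\pi)=\sum_xe_x\Hom_{G(k)}(\CE,\pi)$. By Proposition \ref{prop:right},
\[
e_xR'(\pi)=\Hom_{G_{x,0+}}(\CE_x,\ep_x\pi).
\]
Combine this with \eqref{eq:epsR} and the invertibility of $\CE_x$. The unit of the adjunction becomes an isomorphism after applying any $e_x$, and the counit after applying any $\ep_x$. So both are isomorphisms.

Let $\rho$ be irreducible, and choose $x$ with $e_x\rho\ne0$. Then $\rho$ is cuspidal if and only if $\{l:e_xle_x\rho\neq0\}$ is compact modulo the center. The analogous criterion holds for $R(\rho)$ and $\ep_x$. The end of the last proof shows that $\CH(G_{x,0+})\ep_xl\CE_x$ is exactly the summand of \eqref{eq:double} attached to $l$, for $z=x$. Hence $\ep_xl\ep_xR(\rho)=0$ if and only if $e_xle_x\rho=0$. Also $\ep_x\gamma\ep_x=0$ for $\gamma\notin G_{x,0+}L(k)G_{x,0+}$. As $Z_L(k)/Z_G(k)$ is compact, $\rho$ is cuspidal if and only if $R(\rho)$ is.
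\end{proof}

\section{Relation to depth zero}\label{sec:depthzero}

\begin{proof}[Proof of Theorem \ref{thm:trans}]
We may assume $M\ne G$. Let $\Omega_M$ be the image of $\Omega$ modulo $W_M$, and use the notation of \S\ref{sec:irred} for $(M,\Omega_M)$. By Lemma \ref{lem:serre} it suffices to show that, for every rational $L$-type $\tau$ of class $\Omega$, the map \eqref{eq:kunneth} induces an isomorphism
\[
R^s_{M,G}\bigl(H^j(X^M)e_\tau\bigr)\longrightarrow H^{s+j}(X)e_\tau .
\]
By Proposition \ref{prop:leading} for $L\subseteq M$, we have $H^j(X^M)e_\tau\in\Rep(M)_{\Omega_M}$. So both sides lie in $\Rep(G)_{M,\Omega_M}$, by Theorems \ref{thm:main}(3) and \ref{thm:local}(1). It is therefore enough to apply $\ep_y$ for each $y\in\CB(M)$.

By \eqref{eq:epsR}, the left side becomes $\CE_y\otimes_{M_{y,0+}}H^j(X^M)e_\tau$. By Theorem \ref{thm:local}(2), the right side becomes $\ep_yH^{s+j}(Y_yX^M)e_\tau$. The map between them is an isomorphism by \eqref{eq:kunneth2} and Proposition \ref{prop:Y}.
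\end{proof}

\begin{lemma}\label{lem:twist}
Let $\phi$ be a smooth character of $M(k)$ which is trivial on $M_{\rm der}(k)$. Then $R^j_{L,M}(\phi\otimes\rho)\cong\phi\otimes R^j_{L,M}(\rho)$.
\end{lemma}
\begin{proof}
Extend $\phi$ to $(M/M_{\rm der})(k)$. Its composite with the map $X^M\to(M/M_{\rm der})(k)$ is a locally constant function $f$ with $f(\gamma gl)=\phi(\gamma)f(g)\phi(l)$. Multiplication by $f$ on $H^j(X^M)$ gives the isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:yu}]
At every point of $\CB(G^i)$, the character $\phi_i$ restricts to a type of depth $r_i$ which is trivial on all root subgroups. Let $\Omega_i$ be its class. Yu's genericity conditions imply that its stabilizer in the Weyl group of $G^{i+1}$ is the Weyl group of $G^i$. So $\Omega_i$ is regular for $G^i\subseteq G^{i+1}$.

If $\pi$ has depth $<r_i$, then $\phi_i\otimes\pi\in\Rep(G^i)_{\Omega_i}$. Let $s_i$ be the $i$-th term of the sum defining $s$, and put
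\[
\mathcal I_i(\pi)=R^{s_i}_{G^i,G^{i+1}}(\phi_i\otimes\pi).
\]
By Theorem \ref{thm:main}, this functor is exact and fully faithful, preserves irreducibility, and has values of depth $\le r_i$. Put $\mathcal I=\mathcal I_{d-1}\circ\dots\circ\mathcal I_0$.

Let $\rho'$ be a representation of $L(k)$ of depth $<r_i$. By Proposition \ref{prop:leading}, $R^j_{L,G^i}(\rho')$ also has depth $<r_i$. Theorem \ref{thm:trans} for $L\subseteq G^i\subseteq G^{i+1}$, together with Lemma \ref{lem:twist}, gives
\[
R^{s_i+j}_{L,G^{i+1}}(\phi_i\otimes\rho')\cong\mathcal I_i\bigl(R^j_{L,G^i}(\rho')\bigr).
\]
Apply this to $\rho'=\phi_{i-1}\cdots\phi_0\otimes\rho$ for $i=0,\dots,d-1$.
\end{proof}

\end{document}
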